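\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[left=3cm,right=3cm,top=3cm,bottom=4cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\theoremstyle{plain}
\newtheorem*{theorem}{Theorem}
\newtheorem*{proposition}{Proposition}
\newtheorem*{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\renewcommand{\hat}[1]{\widehat{#1}}
\renewcommand{\tilde}[1]{\widetilde{#1}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
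\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\DT}{\mathsf{DT}}
\newcommand{\PI}{\mathsf{PI}}
\newcommand{\fix}{\mathrm{fix}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\git}{/\!\!/}
\newcommand{\sg}[1]{\langle #1\rangle}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\cHom}{\mathcal{H}\mathit{om}}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\slope}{sl}

\title{Generalized Donaldson--Thomas invariants\\ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

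\begin{document}

\maketitle

\begin{abstract}
  For a projective Calabi--Yau threefold over an algebraically closed
  field of any characteristic, we construct generalized
  Donaldson--Thomas invariants counting semistable sheaves. They
  satisfy the pair formula and the wall-crossing formula of Joyce and
  Song, and are preserved by specialization, including from
  characteristic $0$ to characteristic $p$. Behrend functions are not
  used. The main tool is an intersection-theoretic proof of the simple
  wall-crossing formula which works in every characteristic and needs
  no torus action on the threefold.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{}

Fix an algebraically closed field $k$ and a smooth connected
projective threefold $X$ over $k$, with $K_X\cong\cO_X$ and an ample
line bundle $\cO_X(1)$. Nothing is assumed about the characteristic of
$k$ or about $H^1(\cO_X)$. Choose a prime $\ell$ invertible in $k$.
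The {\it class} of a sheaf is its Chern character in $\bigoplus_i
H^{2i}(X,\bQ_\ell(i))$. The Euler form $\chi(\alpha,\beta)$ on classes
is anti-symmetric.

Let $\cC$ be the abelian category consisting of $0$ and the Gieseker
semistable sheaves with a given reduced Hilbert polynomial. Write
$r(E)\in\bZ_{>0}$ for the multiplicity of $0\neq E\in\cC$. Any $W\in
K(X)\otimes\bQ$ gives a function $\theta(E)\coloneqq\chi(E\otimes W)$
and a {\it slope} $\theta/r$. An object of $\cC$ is {\it
  $\theta$-semistable} if none of its subobjects has larger slope.
Thus $\theta=0$ is Gieseker stability, and other $\theta$ are twisted
stability conditions refining it.

\subsection{}

For a projective scheme $Y$ and a K-theory class $\bT$ of rank zero on
it, set
\begin{equation}\label{eq:count}
  \#(Y,\bT)\coloneqq\deg\left\{c(\bT)^{-1}\cap c_F(Y)\right\}_0,
\end{equation}
where $c_F$ is Fulton's canonical class. If $Y$ has a perfect
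obstruction theory with virtual tangent class $\bT$, this is the
degree of the virtual cycle \cite{BF,Siebert}. For example, if $\alpha$
has no strictly $\theta$-semistable objects, the moduli space
$M_\alpha(\theta)$ of stable objects is projective, and its
Donaldson--Thomas invariant \cite{Thomas} is
\begin{equation}\label{eq:stable}
  \#\left(M_\alpha(\theta),-\cH\right),\qquad
  \cH\coloneqq R\cHom_\pi(\cE,\cE).
\end{equation}
Here and below, $\cE$ is a (possibly twisted) universal sheaf and
$\pi$ is the projection along $X$.

\subsection{}

Over $\mathbb{C}$, Joyce and Song \cite{JS} extended \eqref{eq:stable}
to classes with strictly semistable objects, and proved that the
resulting rational numbers are deformation invariant and obey a
wall-crossing formula; see also \cite{KS}. Bussi \cite{Bussi} treated
algebraically closed fields of characteristic zero. Both works rest on
Behrend's theorem \cite{Behrend} that virtual counts are weighted
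Euler characteristics, and on pushforward of constructible functions.
These are tools of characteristic zero.

As far as we know, it has remained open whether the theory exists in
characteristic $p$. The question cannot be answered by lifting,
because there are Calabi--Yau threefolds with no lift to
characteristic zero \cite{Hirokado,Schroer}. We answer it here.

\subsection{}

A line bundle $L$ is a {\it framing} for $\alpha$ if $H^{>0}(E\otimes
L)=0$ and $H^0(E\otimes L)\neq0$ for all $0\neq E\in\cC$ with $r(E)\le
r(\alpha)$. By boundedness \cite{Langer1}, $\cO_X(n)$ is a framing for
$n\gg0$. Put $\lambda_L(\beta)\coloneqq\chi(\beta\otimes L)$.

A {\it stable pair} is a $\theta$-semistable $E$ with a section of
$E\otimes L$ which lies in $E'\otimes L$ neither for $E'=0$ nor for
any proper subobject $E'$ of the same slope. Stable pairs of class
$\alpha$ form a projective scheme $P_\alpha(\theta,L)$; see
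\S\ref{lem:git}. With $\cV\coloneqq\pi_*(\cE\otimes L)$, define
\[ \PI_\alpha(\theta,L)\coloneqq
   \#\left(P_\alpha(\theta,L),\,-\cH+\cV-\cV^\vee\right)\in\bZ. \]
Write $\sg{n}\coloneqq(-1)^{n-1}n$. Let $\fg$ be the Lie algebra over
$\bQ$ with a basis element $x_\alpha$ for each class of a non-zero
object of $\cC$, with bracket
\[ [x_\alpha,x_\beta]\coloneqq\sg{\chi(\alpha,\beta)}\,x_{\alpha+\beta}, \]
completed with respect to $r$.

\begin{theorem}\label{thm:main}
  There are unique numbers $\DT_\alpha(\theta)\in\bQ$ with the
  following properties.
  \begin{enumerate}
  \item For every framing $L$,
    \begin{equation}\label{eq:pairs}
      \PI_\alpha(\theta,L)=
      \sum_{\substack{n>0\\ \alpha_1+\cdots+\alpha_n=\alpha}}\frac1{n!}
      \prod_{i=1}^n\Big\langle\lambda_L(\alpha_i)
      -\chi\Big(\sum_{j<i}\alpha_j,\alpha_i\Big)\Big\rangle
      \DT_{\alpha_i}(\theta),
    \end{equation}
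    where all $\alpha_i$ have the same slope as $\alpha$.
  \item If $\alpha$ has no strictly $\theta$-semistable objects, then
    $\DT_\alpha(\theta)$ equals \eqref{eq:stable}.
  \item The product
    \begin{equation}\label{eq:wcf}
      \prod_{s\ \mathrm{decreasing}}\exp\Big(
      \sum_{\theta(\alpha)/r(\alpha)=s}\DT_\alpha(\theta)\,x_\alpha\Big)
      \in\exp\fg
    \end{equation}
    is independent of $\theta$.
  \item Suppose that $X$, $\cO_X(1)$, $W$ and the trivialization of
    $K_X$ extend to a smooth projective family over a complete
    discrete valuation ring $\Lambda$ with residue field $k$, of equal
    or mixed characteristic. Then $X$ and the geometric generic fiber
    have the same $\DT_\alpha(\theta)$.
  \end{enumerate}
\end{theorem}

In part 4, the cohomology groups of the two fibers are identified by
smooth proper base change, and $\DT_\alpha(\theta)\coloneqq0$ if no
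object has class $\alpha$.

\subsection{}

If $k=\mathbb{C}$ and $H^1(\cO_X)=0$, then $-\cH+\cV-\cV^\vee$ is the
virtual tangent class of Joyce--Song pairs, and \eqref{eq:pairs} for
$\theta=0$ is \cite[Theorem 5.27]{JS}. So $\DT_\alpha(0)$ is their
invariant. By part 4, it can be computed on any good reduction as
above. For non-liftable $X$, the invariants are new. As an application
of part 3, we show that the invariants of one-dimensional sheaves do
not depend on the polarization (Corollary~\ref{cor:curves}).

Our wall-crossing formula concerns refinements of a Gieseker
stability. We do not treat weak stability conditions or other hearts
in $D^b(X)$, and we make no claim about integrality of BPS numbers.

\subsection{}

For one fixed $L$, the equations \eqref{eq:pairs} can be solved
uniquely for $\DT_\alpha(\theta)$ by induction on $r(\alpha)$. The
work lies in comparing the solutions for different $L$ and $\theta$.
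To do so, we:
\begin{enumerate}
\item (\S\ref{sec:virtual}) construct obstruction theories on affine
  bundles over moduli spaces of framed sheaves;
\item (\S\ref{sec:wall}) compute the change of the count
  \eqref{eq:count} across a wall whose stabilizers are one-dimensional
  tori;
\item (\S\ref{sec:flags}) decorate sheaves with two full flags, so
  that only such walls occur;
\item (\S\ref{sec:lie}) show that the counts of flagged sheaves are
  the coefficients in the factorizations of a single group element.
\end{enumerate}

Flags were used to simplify walls by Mochizuki \cite{Mochizuki} and
Joyce \cite{Joyce}. Joyce also compares two framings by using both at
once, and organizes the result with Lie algebras. Step 1 is the
symmetrized pullback of Liu \cite[\S2]{Liu} on an affine scheme; see
\cite{KLT,BKLT} for its later development, including the use of affine
bundles.

The main new point is step 2. Over $\mathbb{C}$, its conclusion is due
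to Kiem and Li \cite{KL}, and the blow-up we use is a form of their
intrinsic blow-up. When a torus scales $K_X$ with a non-trivial weight
$t$, there is a different proof by localization on a symmetrized master
space \cite[\S5]{Liu}. That relation reads $0=0$ at $t=1$, and a
projective Calabi--Yau threefold has no such torus. We use instead a
cosection which vanishes exactly on the wall, to first order. It
annihilates the equations of the moduli space by construction, so no
argument by differentiation is needed.

\section{Virtual counts and affine bundles}
\label{sec:virtual}

\subsection{}

All Chow groups have rational coefficients. For a quasi-projective
scheme $Y$, closed in a smooth scheme $A$, the class $c_F(Y)\coloneqq
c(T_A)\cap s(Y,A)$ does not depend on $A$ \cite[Example
  4.2.6]{Fulton}.

\begin{definition}
  For a K-theory class $\bT$ of constant rank $d$ on $Y$, set
  \[ [Y]_\bT\coloneqq\left\{c(\bT)^{-1}\cap c_F(Y)\right\}_d\in\CH_d(Y). \]
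\end{definition}

\subsection{}
\label{sec:properties}

We will use three properties of these classes.
\begin{enumerate}
\item[(a)] Let $\cI$ be the ideal of $Y\subset A$, and let
  $N^\vee\twoheadrightarrow\cI/\cI^2$ be a surjection from a vector
  bundle. Then $0_N^![C_{Y/A}]=[Y]_{T_A-N}$ by \cite[Example
    4.1.8]{Fulton}. In particular, if $Y$ is the zero scheme of a
  section $s$ of a bundle $N$ on $A$, then $[Y]_{T_A-N}$ is the
  localized top Chern class $\se(N,s)\cap[A]$.
\item[(b)] Let $f\colon Y'\to Y$ be smooth. Embed $Y'$ in $Y\times A'$
  with $A'$ smooth. Its normal cone in $A\times A'$ is an extension of
  $f^*C_{Y/A}$ by its normal bundle in $Y\times A'$, so
  $c_F(Y')=c(T_f)\cap f^*c_F(Y)$. Hence
  \[ [Y']_{f^*\bT+T_f}=f^*[Y]_\bT. \]
  If moreover $Y,Y'$ are projective, $\rank\bT=0$, and the fibers have
  dimension $m$ and Euler characteristic $e$, then
  \[ \#(Y',f^*\bT+T_f-T_f^\vee)=(-1)^m e\cdot\#(Y,\bT). \]
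\item[(c)] Segre classes are multiplicative under products of schemes,
  so $\#$ is too.
\end{enumerate}
The definition and the identities of cycles hold equivariantly for a
torus, by passing to mixed spaces \cite{EG1}.

\subsection{}
\label{sec:jouanolou}

For a projective scheme $Y\subset\bP^n$, let $\tilde Y\subset
Y\times(\bP^n)^\vee$ be the complement of the incidence divisor. This
is Jouanolou's affine bundle \cite{Jouanolou}. The scheme $\tilde Y$ is
affine. It is the complement of a hyperplane bundle in a projective
bundle over $Y$, so pullback $\CH(Y)\to\CH(\tilde Y)$ is an
isomorphism.

\subsection{}

\begin{lemma}\label{lem:conormal}
  Let $\bG\to\bL_Y$ be a perfect obstruction theory on an affine
  scheme $Y$, and let $Y\subset A$ be a closed embedding in a smooth
  scheme, with ideal $\cI$. Then the map $\bG\to\tau^{\ge-1}\bL_Y$ is
  represented by a chain map
  \[ [\cP\to\Omega_A|_Y]\longrightarrow[\cI/\cI^2\to\Omega_A|_Y] \]
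  which is the identity in degree $0$ and surjective in degree $-1$,
  with $\cP$ locally free. This also holds equivariantly for a torus.
\end{lemma}

\begin{proof}
  Equivariant vector bundles on $Y$ are projective objects. So the map
  is represented by a chain map from a complex $[G^{-1}\to G^0]$ of
  bundles. After adding an acyclic complex, $G^0\to\Omega_A|_Y$ is
  onto; write $G^0=K\oplus\Omega_A|_Y$ with $K$ the kernel. The
  definition of an obstruction theory says that
  \[ G^{-1}\to G^0\oplus\cI/\cI^2\to\Omega_A|_Y\to0 \]
  is exact. Thus $K\oplus0$ lifts to $G^{-1}$, and $[K\to K]$ splits
  off. The same exact sequence shows that
  $\cP\coloneqq\ker(G^{-1}\to K)$ surjects onto $\cI/\cI^2$.
\end{proof}

\subsection{}

Let $\fM$ be the stack of objects of $\cC$. It has an obstruction
theory $\bE\coloneqq(\cH[1])^\vee\to\bL_\fM$, meaning a morphism whose
cone has cohomology in degrees $\le-2$. This is valid over any base
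ring: $\fM$ is the truncation of a derived stack with tangent complex
$\cH[1]$ \cite{TV}; see also \cite{Kuhn}. Serre duality gives
$\bE\cong\cH[2]$.

\begin{lemma}\label{lem:obstruction}
  Let $h\colon Y\to\fM$ and $a\colon\tilde Y\to Y$ be smooth, where $Y$
  is a scheme and $\tilde Y$ is affine. Let $h^*\cH\to T_h$ be a
  morphism such that $\End(\cE_y)\to T_h|_y$ is injective at every
  point $y$. Then $\tilde Y$ has a perfect obstruction theory
  $\phi\colon\bG\to\bL_{\tilde Y}$ with virtual tangent class
  \[ -\cH+T_h-T_h^\vee+T_a, \]
  and a morphism $\partial\colon T_h[1]\to\bG$ with
  $\phi\circ\partial=0$. For every affine $S\to\tilde Y$, the sequence
  \begin{equation}\label{eq:end}
    0\to\End(\cE_S)\to T_h|_S\xrightarrow{\partial}h^{-1}(\bG|_S)
  \end{equation}
  is exact. If a torus acts on the given data, with $h$ invariant,
  then $\bG,\phi,\partial$ can be chosen equivariant.
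\end{lemma}

\begin{proof}
  Put $g\coloneqq h\circ a$. The connecting map $\Omega_g[-1]\to
  g^*\bL_\fM$ lifts to $g^*\bE$, since $\tilde Y$ is affine and the
  cone of $g^*\bE\to g^*\bL_\fM$ has no cohomology in degree $1$. Let
  $\bF$ be the cone of a lift. It maps to $\bL_{\tilde Y}$, and this
  map is an obstruction theory by the five lemma.

  The morphism $g^*\bE\cong\cH[2]\to T_h[2]$ extends to $\bF$, because
  $\operatorname{Ext}^3(\Omega_g,T_h)=0$. Define $\bG$ and $\partial$
  by the triangle
  \[ T_h[1]\xrightarrow{\partial}\bG\to\bF\to T_h[2], \]
  and let $\phi$ be the composite $\bG\to\bF\to\bL_{\tilde Y}$. The map
  $\bG\to\bF$ is bijective on $h^{\ge0}$ and surjective on $h^{-1}$, so
  $\phi$ is an obstruction theory. We have
  $h^{-2}(\bF|_S)=\End(\cE_S)$. The hypothesis therefore gives
  $h^{\le-2}(\bG|_y)=0$ at all points, so $\bG$ has amplitude
  $[-1,0]$. The remaining claims are read off from the triangle.
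\end{proof}

\section{Crossing a simple wall}
\label{sec:wall}

\subsection{}
\label{sec:wall-setup}

Let $\sT$ be the multiplicative group, with coordinate $t$, and let
$z$ be the first Chern class of its weight-one representation. In this
section, $R$ is a finite type $\sT$-scheme with an invariant affine
morphism to a projective scheme $Q=R\git\sT$. We assume that $\sT$ acts
freely outside the fixed scheme $Z\coloneqq R^\sT$.

Let $R_+\subset R$, resp.\ $R_-\subset R$, be the open set of points
with no limit as $t\to\infty$, resp.\ $t\to0$. The quotients
$Y_\pm\coloneqq R_\pm/\sT$ are GIT quotients, projective over $Q$. Put
$\tilde R\coloneqq R\times_Q\tilde Q$. This is an affine scheme, whose
fixed scheme $\tilde Z\coloneqq Z\times_Q\tilde Q$ is an affine bundle
over $Z$ as in \S\ref{sec:jouanolou}.

\subsection{}

\begin{proposition}\label{prop:wall}
  Let $\bT$ be an equivariant K-theory class of rank zero on $R$.
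  Suppose that:
  \begin{enumerate}
  \item $\bT|_Z=\bT^\fix+F-F^\vee$, where $\bT^\fix$ has weight $0$ and
    $F$ has weight $1$;
  \item $\tilde R$ has an equivariant perfect obstruction theory
    $\bG\to\bL_{\tilde R}$ with virtual tangent class $\bT+T_{\tilde
      R/R}$;
  \item there is an invariant section $\sigma$ of $h^{-1}(\bG)$, mapping
    to zero in $h^{-1}(\bL_{\tilde R})$, with the following property. A
    morphism from $S=\Spec k$ or $S=\Spec k[\epsilon]/\epsilon^2$ to
    $\tilde R$ factors through $\tilde Z$ if and only if $\sigma$
    vanishes in $h^{-1}(\bG|_S)$.
  \end{enumerate}
  Then, summing over the connected components $Z'\subset Z$,
  \[ \#(Y_+,\bT)-\#(Y_-,\bT)=\sum_{Z'}\sg{\rank F|_{Z'}}\cdot\#(Z',\bT^\fix). \]
\end{proposition}

The proof occupies the rest of this section. We express the left hand
side as a residue along $Z$, and compute the residue on a blow-up of a
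neighborhood of $\tilde Z$.

\subsection{}

\begin{definition}
  Let $\xi\in\CH^\sT(R\setminus Z)$, and extend it to $R$. By the
  localization theorem \cite{EG2}, after inverting $z$ the extension
  is the pushforward of a unique element of $\CH(Z)[z^{\pm1}]$. The {\it
    residue} $\Res\xi\in\CH(Z)$ is the coefficient of $z^{-1}$ in this
  element.
\end{definition}

Two extensions differ by an element of $\CH(Z)[z]$, so $\Res\xi$ is
well defined. The definition applies to any $\sT$-scheme and its fixed
scheme. It commutes with pullback along a smooth equivariant morphism
$R'\to R$ for which the preimage of $Z$ is the fixed scheme of $R'$.

\subsection{}

\begin{lemma}\label{lem:master}
  Let $\xi\in\CH_1^\sT(R\setminus Z)$, and let
  $\xi_\pm\in\CH_1^\sT(R_\pm)=\CH_0(Y_\pm)$ be its restrictions. Then
  $\deg\xi_+-\deg\xi_-=\deg\Res\xi$.
\end{lemma}

\begin{proof}
  Consider the master space $M\coloneqq(R\times\bP^1)\git\sT$
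  \cite{Thaddeus}, for a linearization with opposite non-zero weights
  at the two fixed points of $\bP^1$. It is projective. It is obtained
  from $R$ by completing the $\sT$-torsors $R_\pm\to Y_\pm$ to line
  bundles $U_\pm\to Y_\pm$ of weight $\mp1$, and $M^\sT=Z\sqcup
  Y_+\sqcup Y_-$.

  Extend $\xi$ to $M$. Let $c_\pm=\mp z+c_1(U_\pm)$ be the equivariant
  first Chern class of $U_\pm$. In $\CH^\sT(U_\pm)\cong\CH(Y_\pm)[z]$,
  the extension equals $\xi_\pm+c_\pm\eta_\pm$ for some $\eta_\pm$. Its
  localized component on $Y_\pm$ is thus $\xi_\pm/c_\pm+\eta_\pm$, whose
  $z^{-1}$ coefficient is $\mp\xi_\pm$. The pushforward of the extension
  to a point is a polynomial in $z$. Taking its $z^{-1}$ coefficient
  gives $0=\deg\Res\xi-\deg\xi_++\deg\xi_-$.
\end{proof}

Take $\xi\coloneqq[R\setminus Z]_{\bT+\cO}$. Then $\xi_\pm=[Y_\pm]_\bT$
by \S\ref{sec:properties}(b). So it remains to prove
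\begin{equation}\label{eq:goal}
  \Res\,[R\setminus Z]_{\bT+\cO}=\sg{\rank F}\cdot[Z]_{\bT^\fix},
\end{equation}
where $\rank F$ is a locally constant function on $Z$.

\subsection{}

\begin{lemma}\label{lem:chart}
  There exist:
  \begin{itemize}
  \item a representation $A_0\oplus V$ of $\sT$ with fixed part $A_0$,
    and an affine scheme $A$, equivariantly \'etale over it, such that
    $A^\sT$ is the preimage of $A_0$;
  \item an equivariant bundle $N=N_0\oplus N_1$ on $A$, such that on
    $A^\sT$ the summand $N_0$ is the fixed part and $N_1$ is the moving
    part;
  \item invariant sections $s=(s_0,s_1)$ of $N$ and
    $\sigma=(\sigma_0,\sigma_1)$ of $N^\vee$, with $\sigma(s)=0$;
  \item an equivariant \'etale map from the zero scheme $R'$ of $s$ to
    $\tilde R$, which is an isomorphism over $\tilde Z$,
  \end{itemize}
  such that $\bG|_{R'}\cong[N^\vee\to\Omega_A]|_{R'}$ and $\sigma$
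  restricts to the given section.
\end{lemma}

\begin{proof}
  Embed $\tilde R$ in a representation $A=A_0\oplus V$ with $V\neq0$,
  and apply Lemma~\ref{lem:conormal}. We get
  $\cP\twoheadrightarrow\cI/\cI^2$, and $\sigma$ is an invariant section
  of its kernel.

  The scheme $\tilde Z$ is closed in the affine scheme $A\git\sT$. A
  vector bundle on a closed subscheme of an affine scheme extends to
  some affine \'etale neighborhood which is an isomorphism over that
  subscheme \cite[More on Algebra, ``Lifting'']{Stacks}. Apply this to
  the weight summands of $\cP|_{\tilde Z}$. Base change $A$ and
  $\tilde R$ to the neighborhood, and call the latter $R'$. Pulling
  back the extended bundles and restoring their weights gives
  $N^\vee=N_0^\vee\oplus N_1^\vee$ on $A$.

  Since $\sT$ is linearly reductive, invariant functions separate
  disjoint closed invariant subsets of $A$. So we may discard any
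  closed invariant subset disjoint from $\tilde Z$, by inverting an
  invariant function equal to $1$ on $\tilde Z$. Call this {\it
    shrinking}.

  The identity of $\cP|_{\tilde Z}$ lifts to an equivariant map
  $N^\vee|_{R'}\to\cP$, which is an isomorphism after shrinking. Lift
  $\cP\to\cI/\cI^2$ to an equivariant map $s\colon N^\vee\to\cI$. By
  Nakayama's lemma it is surjective along $R'$, and so everywhere after
  shrinking. Finally lift $\sigma$ to an invariant section of $N^\vee$.
  Then $\sigma(s)\in\cI^2=s(\cI N^\vee)$, so subtracting an invariant
  section of $\cI N^\vee$ makes $\sigma(s)=0$.
\end{proof}

\subsection{}
\label{sec:blowup}

Let $\hat A$ be the blow-up of $A$ along $A^\sT$, with exceptional
divisor $D=\bP(V)\times A^\sT$. The sections $s_1$ and $\sigma_1$
vanish on $A^\sT$, because they are invariant. They therefore induce
\[ \hat s_1\in H^0\big(\hat A,N_1(-D)\big),\qquad
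   \hat\sigma_1\colon N_1(-D)\to\cO(-2D). \]
Let $B\subset\hat A$ be the reduced zero locus of $s_0$, and let
$\hat R\subset B$ be the zero locus of $\hat s_1$. As sets, $B\cap
D=\bP(V)\times\tilde Z$ and $\hat R\setminus D=R'\setminus\tilde Z$.
The map $\hat R\to R'$ is proper.

\begin{lemma}
  The section $\hat\sigma_1(\hat s_1)$ vanishes on $B$. After
  shrinking, $\hat\sigma_1$ is surjective along $\hat R$.
\end{lemma}

\begin{proof}
  We have $\sigma_1(s_1)=-\sigma_0(s_0)$, which proves the first claim
  on $B\setminus D$. Fix a closed point $y\in\tilde Z$ and expand along
  the formal slice through $y$ with coordinate $v\in V$. The series
  $s_0$ and $\sigma_0$ are invariant, and they vanish at $v=0$, the
  latter by hypothesis 3. So both are $O(v^2)$, and
  $\sigma_1(s_1)=O(v^4)$. Its quadratic term is the restriction of
  $\hat\sigma_1(\hat s_1)$ to $\bP(V)\times\{y\}$, which is thus zero.
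  As $B$ is reduced, the first claim follows.

  Now let $([v],y)\in\hat R\cap D$. Then $ds(v)=0$, so $v$ is tangent to
  $R'$. It is not tangent to $\tilde Z$. By hypothesis 3,
  $d\sigma(v)\neq0$. Since $d\sigma_0(v)=0$, the map $\hat\sigma_1$ is
  non-zero at this point. The zeros of $\hat\sigma_1$ on $\hat R$
  therefore have closed invariant image in $A$ disjoint from $\tilde
  Z$, and shrinking removes them.
\end{proof}

\subsection{}

Near $\hat R$, the kernel $N'\coloneqq\ker\hat\sigma_1$ is a vector
bundle, and $\hat s_1|_B$ is a section of it. Define
\[ \hat\xi\coloneqq\se(N',\hat s_1)\cap\se(N_0,s_0)\cap[\hat A]
   \in\CH^\sT(\hat R). \]
Near $R'\setminus\tilde Z$, there is an exact sequence $0\to
N'\to\ker\sigma\to N_0\to0$, and $s$ is a section of $\ker\sigma$.
Functoriality of Gysin maps \cite[Theorem 6.5]{Fulton} shows that
$\hat\xi$ restricts there to $\se(\ker\sigma,s)\cap[A]$. By
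\S\ref{sec:properties}(a,b), this is the pullback of $[R\setminus
  Z]_{\bT+\cO}$. Hence the pushforward of $\hat\xi$ to $R'$ computes
the pullback to $\tilde Z$ of the left hand side of \eqref{eq:goal}.

Let $H\coloneqq c_1^\sT(\cO_{\bP(V)}(1))$, so that $\cO(D)|_D$ has
first Chern class $-H$. This class is invertible once $z$ is, because
$V$ has no zero weight. All fixed points of $\hat R$ lie on $D$. By
localization, $\hat\xi$ is therefore the pushforward of $(-H)^{-1}\cap
(D\cdot\hat\xi)$ from $\hat R\cap D$. Intersection with $D$ commutes
with Gysin maps, and $\tilde Z$ is the zero scheme of $s_0$ on $A^\sT$.
Writing $p\colon\bP(V)\times\tilde Z\to\tilde Z$, we must thus find the
$z^{-1}$ coefficient of
\begin{equation}\label{eq:local}
  p_*\left((-H)^{-1}\cap\se(N',\hat s_1)\cap p^*\eta\right),\qquad
  \eta\coloneqq\se(N_0,s_0)\cap[A^\sT].
\end{equation}
By \S\ref{sec:properties}(a,b) again, $\eta$ is the pullback of
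$[Z]_{\bT^\fix}$.

\subsection{}

\begin{proof}[Proof of Proposition~\ref{prop:wall}]
  Replace $\eta$ in \eqref{eq:local} by the class of a subvariety
  $S\subset\tilde Z$. Hypothesis 1 gives $\rank N_1=\dim V$. For
  dimension reasons, the result is then $\sum_{i\ge0}z^{-1-i}\eta_i$
  with $\eta_i\in\CH_{\dim S-i}(S)$. So $\eta_0$ is a multiple of $[S]$,
  and we can compute the multiple over a geometric generic point of
  $S$.

  At this point, let $d\colon V\to N_1$ and $b\colon V\to N_1^\vee$ be
  the derivatives of $s_1$ and $\sigma_1$, and let $K\coloneqq\ker d$.
  By Lemma~\ref{sec:blowup}, $b$ is injective on $K$, and $b(v)(dv)=0$
  for all $v$. Polarizing gives
  \[ b(v)(dv')+b(v')(dv)=0, \]
  so $b(v)$ kills $\im d$ when $v\in K$. Since $\dim K=\dim\coker d$,
  we obtain an equivariant isomorphism $\coker d\cong K^\vee$. The zero
  scheme of $\hat s_1$ on $\bP(V)$ is $\bP(K)$, and its excess bundle is
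  \[ \ker\big(K^\vee\otimes\cO(1)\to\cO(2)\big). \]

  Let $w_1,\ldots,w_n$ be the weights of $K$. Integration over $\bP(K)$
  divides by $\prod_i(H+w_iz)$ and sums the residues at the roots of
  this product. Our integral is therefore the sum of the residues,
  away from $H=0$, of
  \[ -\frac{dH}{2H^2}\prod_{i=1}^n\frac{H-w_iz}{H+w_iz}. \]
  There is no residue at infinity, so the integral equals
  \[ \frac12\,\frac{d}{dH}\bigg|_{H=0}\prod_{i=1}^n\frac{H-w_iz}{H+w_iz}
     =\frac{(-1)^{n-1}}{z}\sum_{i=1}^n\frac1{w_i}. \]
  Finally $K-K^\vee=V-N_1=F-F^\vee$ as characters. This gives
  $\sum_iw_i^{-1}=\rank F$ and $n\equiv\rank F\bmod2$. Hence
  $\eta_0=\sg{\rank F}[S]$. This proves \eqref{eq:goal} after pullback
  to $\tilde Z$, and that pullback is injective.
\end{proof}

\section{Flagged sheaves}
\label{sec:flags}

\subsection{}

From now on we fix $r_0$ and consider only classes of non-zero objects
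of $\cC$ with $r\le r_0$. By boundedness there are finitely many. Let
$L_1,L_2$ be two framings for all of them, and write
$\lambda_a\coloneqq\lambda_{L_a}$. Fix a set
$\Omega=\Omega_1\sqcup\Omega_2$, where each $\Omega_a$ is a
sufficiently large finite totally ordered set. Elements of different
$\Omega_a$ are incomparable.

\begin{definition}
  A {\it type} is a pair $\gamma=(\beta,I)$ of a class $\beta$ and a
  subset $I\subset\Omega$ with $|I\cap\Omega_a|=\lambda_a(\beta)$ for
  $a=1,2$. Types with disjoint index sets are added componentwise.

  A {\it flagged sheaf} of type $\gamma$ is an object $E\in\cC$ of class
  $\beta$ with increasing full flags $(V_i)_{i\in I\cap\Omega_a}$ in
  $H^0(E\otimes L_a)$ for $a=1,2$. Let $\cL_i$, for $i\in I$, be the
  graded lines of the flags. A subobject $E'\subset E$ has a type,
  whose index set $I(E')$ consists of the $i$ at which $V_i\cap
  H^0(E'\otimes L_a)$ jumps.

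  A {\it parameter} is a pair $\zeta=(\theta,\mu)$ with
  $\mu\in\bQ^\Omega$. Put
  \[ \slope_\zeta(\beta,I)\coloneqq
     \frac{\theta(\beta)+\sum_{i\in I}\mu_i}{r(\beta)}. \]
  The parameter is {\it admissible} for $\gamma$ if $\mu$ is strictly
  decreasing on each $I\cap\Omega_a$. In that case, a flagged sheaf of
  type $\gamma$ is {\it $\zeta$-semistable} if no subobject has larger
  $\slope_\zeta$.
\end{definition}

Each decomposition $\gamma=\gamma_1+\gamma_2$ defines a hyperplane
$\slope_\zeta(\gamma_1)=\slope_\zeta(\gamma_2)$ in the space of
parameters, called a {\it wall} for $\gamma$. The signs of the
coefficients of the $\mu_i$ recover the partition $I=I_1\sqcup I_2$
from the hyperplane. We call $\zeta$ {\it generic} if it lies on no
wall, and {\it simple} if it lies on exactly one. If $\zeta$ is simple,
then $\gamma$ is not a sum of three types of equal slope, so $\zeta$ is
generic for the summands $\gamma_1,\gamma_2$ in any decomposition
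defining the wall.

\subsection{}

\begin{lemma}\label{lem:endomorphisms}
  Let $u\neq0$ be a flag-preserving endomorphism of a $\zeta$-semistable
  flagged sheaf $E$. Then $\im u$ has the same $\slope_\zeta$ as $E$, and
  $u$ is non-zero on $\cL_i$ for all $i\in I(\im u)$.
\end{lemma}

\begin{proof}
  The spaces $u(V_i)$ jump at $J\coloneqq I\setminus I(\ker u)$, and
  $u(V_i)\subset V_i\cap H^0(\im u\otimes L_a)$. As $\mu$ is strictly
  decreasing,
  \[ \sum_{i\in J}\mu_i\le\sum_{i\in I(\im u)}\mu_i, \]
  with equality only if all these inclusions are equalities. On the
  other hand, semistability applied to $\ker u$ and $\im u$ gives
  \[ \slope_\zeta(\im u,J)\ge\slope_\zeta(E,I)\ge\slope_\zeta(\im u,I(\im u)). \]
  So equality holds throughout, which proves both claims.
\end{proof}

\subsection{}

Let $\fY_\gamma(\zeta)$ be the stack of $\zeta$-semistable flagged
sheaves of type $\gamma$, with scalar automorphisms removed.
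Equivalently, one adds a trivialization of any one $\cL_j$.

\begin{lemma}\label{lem:git}
  The stack $\fY_\gamma(\zeta)$ has a projective adequate moduli space
  $Q$. Any algebraic space which is affine over $\fY_\gamma(\zeta)$ is
  affine over $Q$.
\end{lemma}

\begin{proof}
  The moduli space of Gieseker semistable sheaves is a projective good
  quotient $U\git\PGL$ of an open subscheme $U$ of a Quot scheme, in
  any characteristic \cite[Theorem 4.1]{Langer2}. The bundle $U'\to U$
  of pairs of flags is projective over $U$, and $U$ is affine over
  $U\git\PGL$.

  Linearize $U'$ by the relatively ample $\bQ$-line bundle
  $\bigotimes_i\cL_i^{-\mu_i}$, twisted by $\det R\pi_*(\cE\otimes
  W)^{-1}$ and by the power of $\det R\pi_*\cE(n)$, $n\gg0$, which makes
  scalars act trivially. A one-parameter subgroup has a limit in $U$
  exactly when it comes from a filtration in $\cC$. Its
  Hilbert--Mumford weight is then a positive combination of the numbers
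  \[ r(E')\big(\slope_\zeta(E)-\slope_\zeta(E')\big), \]
  where $E'$ runs over the steps of the filtration. We apply the
  Hilbert--Mumford criterion \cite[Proposition 2.5]{King} to the affine
  cone, locally over $U\git\PGL$. It shows that the GIT-semistable
  points are the $\zeta$-semistable ones.

  So the GIT quotient $Q$ is projective, and it is an adequate moduli
  space by \cite[Theorem 9.1.4]{Alper}. An adequately affine morphism
  of algebraic spaces is affine \cite[Theorem 4.3.1]{Alper}, which
  gives the second claim.
\end{proof}

If $\zeta$ is generic, then $\fY_\gamma(\zeta)$ has trivial stabilizers
by Lemma~\ref{lem:endomorphisms}. It is therefore equal to $Q$. We
denote this projective scheme by $Y_\gamma(\zeta)$.

The same argument applies with the flags replaced by a single line of
small positive weight. An endomorphism of a stable pair which kills
the section is zero, since its kernel is a subobject of the same slope
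containing the section. So $P_\alpha(\theta,L)$ is a projective scheme.
With no flags at all, we obtain the space $M_\alpha(\theta)$ of
\eqref{eq:stable}. All of this also holds over $\Lambda$, by
\cite{Langer2,Seshadri}.

\subsection{}

\begin{definition}
  On $\fY_\gamma(\zeta)$, set
  \[ T_\Fl\coloneqq\sum_{i<j}\cL_i^\vee\otimes\cL_j,\qquad
     \bT\coloneqq-\cH+T_\Fl-T_\Fl^\vee. \]
  For admissible generic $\zeta$, let
  $c_\gamma(\zeta)\coloneqq\#(Y_\gamma(\zeta),\bT)$. For disjoint
  $J,J'\subset\Omega$, define
  \begin{align*}
    \nu(J,J')&\coloneqq\big|\{(j,j')\in J\times J':j>j'\}\big|
      -\big|\{(j,j')\in J\times J':j<j'\}\big|,\\
    \tilde\chi\big((\beta,J),(\beta',J')\big)&\coloneqq\chi(\beta,\beta')+\nu(J,J').
  \end{align*}
\end{definition}

\subsection{}

\begin{proposition}\label{prop:flag-wall}
  Let $\zeta_0$ be admissible and simple for $\gamma$, with partition
  $I=I_1\sqcup I_2$. Let $\zeta_\pm$ be nearby parameters on the two
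  sides of the wall, where $\zeta_+$ gives the summands with index set
  $I_1$ the smaller slope. Then
  \begin{equation}\label{eq:simple}
    c_\gamma(\zeta_+)-c_\gamma(\zeta_-)=
    \sum\sg{\tilde\chi(\gamma_1,\gamma_2)}\,
    c_{\gamma_1}(\zeta_0)\,c_{\gamma_2}(\zeta_0).
  \end{equation}
  The sum is over $\gamma=\gamma_1+\gamma_2$ with index sets $I_1,I_2$
  and equal $\slope_{\zeta_0}$.
\end{proposition}

\begin{proof}
  Choose $i\in I_1$ and $j\in I_2$. Let $R$ be the stack of
  $\zeta_0$-semistable flagged sheaves with trivializations of $\cL_i$
  and $\cL_j$, and let $\sT$ rescale the first trivialization. Then
  $[R/\sT]=\fY_\gamma(\zeta_0)$.

  A non-zero subobject of equal slope has index set $I_1$, $I_2$ or
  $I$. So by Lemma~\ref{lem:endomorphisms}, a flag-preserving
  endomorphism which kills $\cL_i$ and $\cL_j$ is zero. Hence $R$ is an
  algebraic space, and by Lemma~\ref{lem:git} it is affine over
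  $Q=R\git\sT$. The algebra of flag-preserving endomorphisms of any
  point is $k$ or $k\times k$, so its stabilizer in $\sT$ is trivial or
  everything. We are in the setting of \S\ref{sec:wall-setup}.

  A fixed family is a direct sum of weight spaces, compatibly with the
  flags. Since $\zeta_0$ is simple, there are two summands, and
  \[ Z=\bigsqcup Y_{\gamma_1}(\zeta_0)\times Y_{\gamma_2}(\zeta_0), \]
  over the decompositions in \eqref{eq:simple}. Normalize the action so
  that $\cE|_Z=\cE_1\oplus\cE_2$ has weights $1$ and $0$. By the Rees
  construction, a point has a limit as $t\to0$, resp.\ $t\to\infty$,
  exactly when it has a subobject of equal slope with index set $I_1$,
  resp.\ $I_2$. Therefore $Y_\pm=Y_\gamma(\zeta_\pm)$.

  We check the hypotheses of Proposition~\ref{prop:wall}. The fixed
  part of $\bT|_Z$ is the sum of the classes $\bT$ of the two factors.
  By Serre duality, the moving part is $F-F^\vee$ with
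  \[ F=-R\cHom_\pi(\cE_2,\cE_1)
     +\sum_{\substack{m\in I_1,\ m'\in I_2\\ m>m'}}\cL_{m'}^\vee\otimes\cL_m
     -\sum_{\substack{m\in I_1,\ m'\in I_2\\ m<m'}}\cL_{m'}^\vee\otimes\cL_m. \]
  This has weight $1$ and rank $\tilde\chi(\gamma_1,\gamma_2)$.

  The map $h\colon R\to\fM$ is smooth and invariant. Its tangent bundle
  $T_h$ is the quotient of $\bigoplus_a\End(\pi_*(\cE\otimes L_a))$ by
  the endomorphisms which preserve the flags and kill $\cL_i$ and
  $\cL_j$. Its class is $T_\Fl+2\cO$. Acting on global sections gives a
  map $h^*\cH\to T_h$, and we saw that it is injective on endomorphisms
  at every point. Lemma~\ref{lem:obstruction} now gives hypothesis 2.

  Let $e$ be the invariant section of $T_h$ represented by
  flag-preserving endomorphisms acting as $1$ on $\cL_i$ and $0$ on
  $\cL_j$, and put $\sigma\coloneqq\partial(e)$. It maps to zero in
  $h^{-1}(\bL_{\tilde R})$, since $\phi\circ\partial=0$. By
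  \eqref{eq:end}, it vanishes over $S$ if and only if $e$ is the image
  of some $u\in\End(\cE_S)$. In that case $u^2-u$ maps to zero in $T_h$,
  so $u$ is idempotent, the flagged family splits, and $S$ maps to
  $\tilde Z$. Conversely, over $\tilde Z$ the projection to $\cE_1$ is
  such a $u$. This is hypothesis 3.

  Proposition~\ref{prop:wall} and \S\ref{sec:properties}(c) give
  \eqref{eq:simple}.
\end{proof}

\subsection{}
\label{sec:pair-chamber}

Pairs appear in a particular chamber. Fix $\gamma=(\beta,I)$, $\theta$
and $a\in\{1,2\}$, and let $i_0\coloneqq\min(I\cap\Omega_a)$. Let
$\zeta(\theta,a)=(\theta,\mu)$ be an admissible parameter with
$\mu_{i_0}=\epsilon>0$ small and all other $|\mu_i|\ll\epsilon$. It is
generic for $\gamma$.

A flagged sheaf is semistable for this parameter exactly when $E$ is
$\theta$-semistable and no proper subobject of the same slope has $i_0$
in its index set. Thus $Y_\gamma(\zeta(\theta,a))$ is a bundle over
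$P_\beta(\theta,L_a)$, whose fiber is a product of two full flag
varieties. Write
\[ \sg{n}!\coloneqq\prod_{m=1}^n\sg{m}=(-1)^{n(n-1)/2}\,n!,\qquad
   \kappa(\beta)\coloneqq\sg{\lambda_1(\beta)}!\,\sg{\lambda_2(\beta)}!. \]
Then \S\ref{sec:properties}(b) gives
\begin{equation}\label{eq:c-pairs}
  c_\gamma(\zeta(\theta,a))=
  \frac{\kappa(\beta)}{\sg{\lambda_a(\beta)}}\,\PI_\beta(\theta,L_a).
\end{equation}

\section{Defining the invariants}
\label{sec:lie}

\subsection{}

\begin{definition}
  Truncate $\fg$ by setting $x_\beta=0$ for $r(\beta)>r_0$. Let
  $\tilde\fg$ be the nilpotent Lie algebra with a basis element
  $x_\gamma$ for each type, and
  \[ [x_\gamma,x_{\gamma'}]\coloneqq
     \sg{\tilde\chi(\gamma,\gamma')}\,x_{\gamma+\gamma'}. \]
  The bracket is zero if $\gamma+\gamma'$ is not a type. As for $\fg$,
  the Jacobi identity holds because the form is additive and
  anti-symmetric. Define
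  \[ \iota\colon\fg\to\tilde\fg,\qquad
     x_\beta\mapsto\kappa(\beta)\sum_I x_{(\beta,I)}. \]
\end{definition}

\subsection{}

\begin{lemma}
  The map $\iota$ is a homomorphism of Lie algebras.
\end{lemma}

\begin{proof}
  Let $K$ be a totally ordered set with $n+n'$ elements, and let
  $c\in\bZ$. For $K=J\sqcup J'$ with $|J|=n$, we have $\nu(J,J')\equiv
  nn'\bmod2$. Reversing the order of $K$ shows that these $\nu(J,J')$
  sum to zero. Hence
  \begin{equation}\label{eq:binomial}
    \sum_{\substack{J\sqcup J'=K\\|J|=n}}\sg{c+\nu(J,J')}
    =(-1)^{nn'}\binom{n+n'}{n}\sg{c}
    =\frac{\sg{n+n'}!}{\sg{n}!\,\sg{n'}!}\,\sg{c}.
  \end{equation}
  Apply this once in $\Omega_1$ and once in $\Omega_2$.
\end{proof}

\subsection{}
\label{sec:formal}

Given a slope function, each element of $\exp\fg$ or $\exp\tilde\fg$
factors uniquely as $\prod_s\exp(\delta_s)$, where $s$ is decreasing
and $\delta_s$ is a combination of basis elements of slope $s$. This
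follows by induction on $r$.

Let $d_\beta$ be the solution of \eqref{eq:pairs} for $\theta=0$ and
$L=L_1$, and put $g\coloneqq\exp\sum_\beta d_\beta x_\beta$. Define
numbers $d_\beta(\theta)$ and $b_\gamma(\zeta)$, for all $\theta$ and
all $\zeta$, by the factorizations
\[ g=\prod_s\exp\sum_{\theta(\beta)/r(\beta)=s}d_\beta(\theta)\,x_\beta,
   \qquad
   \iota(g)=\prod_s\exp\sum_{\slope_\zeta(\gamma)=s}b_\gamma(\zeta)\,x_\gamma. \]

\begin{lemma}
  The function $b_\gamma$ is locally constant away from the walls for
  $\gamma$. At a simple parameter, it satisfies \eqref{eq:simple} with
  $b$ in place of $c$.
\end{lemma}

\begin{proof}
  Let $\zeta$ be close to $\zeta_0$. Strict inequalities of slopes at
  $\zeta_0$ persist at $\zeta$. By uniqueness, the factor of slope $s$
  for $\zeta_0$ is the ordered product of the factors for $\zeta$ whose
  types have $\slope_{\zeta_0}=s$.

  If $\zeta_0$ is generic for $\gamma$, no commutator contributes to
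  $x_\gamma$, so $b_\gamma(\zeta)=b_\gamma(\zeta_0)$. If $\zeta_0$ is
  simple, only single commutators contribute. The
  Baker--Campbell--Hausdorff formula then gives
  \[ b_\gamma(\zeta_0)=b_\gamma(\zeta_\pm)\mp\frac12
     \sum\sg{\tilde\chi(\gamma_1,\gamma_2)}\,
     b_{\gamma_1}(\zeta_0)\,b_{\gamma_2}(\zeta_0), \]
  with the sum as in \eqref{eq:simple}.
\end{proof}

\subsection{}

\begin{lemma}\label{lem:b-pairs}
  Let $\gamma=(\beta,I)$. Let $\Pi_\beta(\theta,L_a)$ be the right hand
  side of \eqref{eq:pairs} for the class $\beta$, with $d(\theta)$ in
  place of $\DT(\theta)$. Then
  \begin{equation}\label{eq:b-pairs}
    b_\gamma(\zeta(\theta,a))=
    \frac{\kappa(\beta)}{\sg{\lambda_a(\beta)}}\,\Pi_\beta(\theta,L_a).
  \end{equation}
\end{lemma}

\begin{proof}
  Work modulo the ideal spanned by types whose index set is not
  contained in $I$. By Lemma~\ref{sec:formal}, we may set $\mu_i=0$ for
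  $i\neq i_0$. For each class $\alpha$, write
  \[ \iota(x_\alpha)=u_\alpha+\sg{\lambda_a(\alpha)}\,y_\alpha, \]
  where $y_\alpha$ involves only index sets containing $i_0$, and
  $u_\alpha$ involves only the others. Types containing $i_0$ span an
  abelian ideal. Since $i_0$ is minimal, \eqref{eq:binomial} applied to
  the remaining indices gives
  \begin{equation}\label{eq:module}
    [u_\alpha,y_{\alpha'}]=
    \sg{\lambda_a(\alpha)-\chi(\alpha',\alpha)}\,y_{\alpha+\alpha'}.
  \end{equation}

  Let $s\coloneqq\theta(\beta)/r(\beta)$. For the parameter
  $(\theta,0)$, the factor of $\iota(g)$ of slope $s$ is $\exp(u+y)$,
  where
  \[ u\coloneqq\sum_\alpha d_\alpha(\theta)\,u_\alpha,\qquad
     y\coloneqq\sum_\alpha d_\alpha(\theta)\sg{\lambda_a(\alpha)}\,y_\alpha \]
  and $\alpha$ runs over the classes of slope $s$. Setting
  $\mu_{i_0}=\epsilon$ raises the slopes of exactly the types containing
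  $i_0$. As $y$ lies in an abelian ideal,
  \[ \exp(u+y)=\exp\Big(\sum_{n>0}\frac1{n!}(\ad u)^{n-1}y\Big)\exp(u). \]
  So $b_\gamma$ is the coefficient of $x_\gamma$ in the sum over $n$.
  Expanding that sum with \eqref{eq:module} gives \eqref{eq:b-pairs}.
\end{proof}

\subsection{}

\begin{proof}[Proof of Theorem~\ref{thm:main}, parts 1--3]
  We claim that $c_\gamma(\zeta)=b_\gamma(\zeta)$ for every type
  $\gamma=(\beta,I)$ and every admissible generic $\zeta$. Induct on
  $r(\beta)$. Both sides are constant on chambers. By
  Proposition~\ref{prop:flag-wall}, Lemma~\ref{sec:formal} and the
  induction hypothesis, they have the same jump at every admissible
  simple parameter. Admissible parameters form a convex open set, so any
  two of its chambers are connected by such crossings. Thus
  $c_\gamma-b_\gamma$ is constant. It vanishes at $\zeta(0,1)$ by
  \eqref{eq:c-pairs}, \eqref{eq:b-pairs} and the definition of the
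  $d_\beta$. This proves the claim.

  Evaluating at $\zeta(\theta,a)$ now gives
  $\PI_\beta(\theta,L_a)=\Pi_\beta(\theta,L_a)$ for all $\theta$ and
  both $a$. So $d_\beta(\theta)$ is the unique solution of
  \eqref{eq:pairs} for $L_1$, and also for $L_2$. The framings and $r_0$
  were arbitrary. This proves part 1, with
  $\DT_\beta(\theta)=d_\beta(\theta)$. The product \eqref{eq:wcf} equals
  $g$ for every $\theta$, which is part 3.

  For part 2, note that $\DT_\beta(\theta)\neq0$ implies that a
  $\theta$-semistable object of class $\beta$ exists. Indeed, either
  $\PI_\beta\neq0$, or a term with $n>1$ in \eqref{eq:pairs} is non-zero
  and induction provides a direct sum of semistable objects. If $\alpha$
  has no strictly semistable objects, it follows that
  $\PI_\alpha=\sg{\lambda_L(\alpha)}\DT_\alpha$. In this case
  $P_\alpha(\theta,L)\to M_\alpha(\theta)$ is smooth with fibers
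  $\bP^{\lambda_L(\alpha)-1}$. By \S\ref{sec:properties}(b),
  $\PI_\alpha$ is $\sg{\lambda_L(\alpha)}$ times \eqref{eq:stable}.
\end{proof}

\subsection{}

\begin{proof}[Proof of Theorem~\ref{thm:main}, part 4]
  Take $L=\cO(n)$ to be a framing on both fibers. Chern characters are
  locally constant in flat families, so stable pairs of class $\alpha$
  form a projective $\Lambda$-scheme $P$ by \S\ref{lem:git}. It
  represents the moduli functor, so its fibers are the spaces of pairs
  on the fibers of the family. By \eqref{eq:pairs} and induction on $r$,
  it suffices to show that the two fibers of $P$ have the same count.

  The map $h\colon P\to\fM$ is smooth with $T_h=\cV$, and evaluation at
  the section is injective on endomorphisms. The proofs of
  Lemmas~\ref{lem:conormal} and~\ref{lem:obstruction} apply relative to
  $\Lambda$. For an embedding of $\tilde P$ in an affine space $A$ over
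  $\Lambda$, they give a surjection $N^\vee\twoheadrightarrow\cI/\cI^2$
  with
  \[ T_{A/\Lambda}-N=-\cH+\cV-\cV^\vee+T_{\tilde P/P}. \]
  Such a surjection defines a bivariant Gysin class \cite[Chow
    Homology, ``Higher codimension gysin homomorphisms'']{Stacks}.
  Apply it to $[A]$. By bivariance and \S\ref{sec:properties}(a,b), the
  result restricts on each fiber to the pullback of the zero-cycle whose
  degree is $\PI_\alpha$.

  Pullback along $\tilde P\to P$ is an isomorphism on Chow groups, over
  $\Lambda$ and on each fiber. The two zero-cycles are therefore the
  restrictions of one class on $P$. Since $P$ is proper over $\Lambda$,
  their degrees agree \cite[\S20.3]{Fulton}.
\end{proof}

\subsection{}

\begin{corollary}\label{cor:curves}
  If $\alpha$ is the class of a one-dimensional sheaf, then
  $\DT_\alpha(0)$ does not depend on the polarization.
\end{corollary}

\begin{proof}
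  Join two polarizations by a segment $H_u$. The slope of a
  one-dimensional sheaf $E$ is $\chi(E)/\deg_uE$, where $\deg_u$ is the
  $H_u$-degree of its support cycle. Only finitely many curve classes
  occur for subsheaves of sheaves of class $\alpha$. So only finitely
  many such subsheaf classes have slope in a given bounded range.
  Comparisons among them change at finitely many values of $u$, all
  rational.

  It is therefore enough to compare a rational $u_0$ with a rational
  $u$ such that no critical value lies between them, except possibly
  $u_0$. Let $\cC$ be the category for $H_{u_0}$ with the slope of
  $\alpha$, and set
  \[ \theta(E)\coloneqq\chi(E)\deg_u\alpha-\chi(\alpha)\deg_uE. \]
  For $\alpha$ and its summands of the same $H_u$-slope, being
  $H_u$-semistable is equivalent to being a $\theta$-semistable object
  of $\cC$. The stable pairs also agree, for a common framing. By part 1
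  of the theorem, the invariant for $H_u$ equals $\DT_\alpha(\theta)$
  for $H_{u_0}$. The Euler form vanishes on one-dimensional sheaves, so
  $\fg$ is abelian. Part 3 gives $\DT_\alpha(\theta)=\DT_\alpha(0)$.
\end{proof}

\phantomsection
\addcontentsline{toc}{section}{References}

\begin{small}
\begin{thebibliography}{BKLT26}

\bibitem[Alp14]{Alper} J.~Alper. Adequate moduli spaces and
  geometrically reductive group schemes. {\it Algebr. Geom.} 1 (2014).

\bibitem[Beh09]{Behrend} K.~Behrend. Donaldson--Thomas type invariants
  via microlocal geometry. {\it Ann. of Math.} 170 (2009).

\bibitem[BF97]{BF} K.~Behrend and B.~Fantechi. The intrinsic normal
  cone. {\it Invent. Math.} 128 (1997).

\bibitem[BKLT26]{BKLT} A.~Bojko, N.~Kuhn, H.~Liu and F.~Thimm.
  Wall-crossing for equivariant DT4 invariants. arXiv:2608.23515.

\bibitem[Bus14]{Bussi} V.~Bussi. Generalized Donaldson--Thomas theory
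  over fields $K\neq\mathbb{C}$. arXiv:1403.2403.

\bibitem[EG98a]{EG1} D.~Edidin and W.~Graham. Equivariant intersection
  theory. {\it Invent. Math.} 131 (1998).

\bibitem[EG98b]{EG2} D.~Edidin and W.~Graham. Localization in
  equivariant intersection theory and the Bott residue formula. {\it
    Amer. J. Math.} 120 (1998).

\bibitem[Ful98]{Fulton} W.~Fulton. {\it Intersection theory}, second
  edition. Springer, 1998.

\bibitem[Hir99]{Hirokado} M.~Hirokado. A non-liftable Calabi--Yau
  threefold in characteristic 3. {\it Tohoku Math. J.} 51 (1999).

\bibitem[Jou73]{Jouanolou} J.-P.~Jouanolou. Une suite exacte de
  Mayer--Vietoris en K-th\'eorie alg\'ebrique. In {\it Lecture Notes in
    Math.} 341, Springer, 1973.

\bibitem[Joy21]{Joyce} D.~Joyce. Enumerative invariants and
  wall-crossing formulae in abelian categories. arXiv:2111.04694.

\bibitem[JS12]{JS} D.~Joyce and Y.~Song. A theory of generalized
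  Donaldson--Thomas invariants. {\it Mem. Amer. Math. Soc.} 217 (2012).

\bibitem[Kin94]{King} A.~D.~King. Moduli of representations of
  finite-dimensional algebras. {\it Quart. J. Math.} 45 (1994).

\bibitem[KL13]{KL} Y.-H.~Kiem and J.~Li. A wall crossing formula of
  Donaldson--Thomas invariants without Chern--Simons functionals. {\it
    Asian J. Math.} 17 (2013).

\bibitem[KLT25]{KLT} N.~Kuhn, H.~Liu and F.~Thimm. Wall-crossing for
  invariants of equivariant 3CY categories. Preprint, 2025.

\bibitem[KS08]{KS} M.~Kontsevich and Y.~Soibelman. Stability
  structures, motivic Donaldson--Thomas invariants and cluster
  transformations. arXiv:0811.2435.

\bibitem[Kuh24]{Kuhn} N.~Kuhn. The Atiyah class on algebraic stacks.
  {\it Forum Math. Sigma} 12 (2024).

\bibitem[Lan04a]{Langer1} A.~Langer. Semistable sheaves in positive
  characteristic. {\it Ann. of Math.} 159 (2004).

\bibitem[Lan04b]{Langer2} A.~Langer. Moduli spaces of sheaves in mixed
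  characteristic. {\it Duke Math. J.} 124 (2004).

\bibitem[Liu23]{Liu} H.~Liu. Semistable refined Vafa--Witten
  invariants. arXiv preprint, 2023.

\bibitem[Moc09]{Mochizuki} T.~Mochizuki. {\it Donaldson type invariants
  for algebraic surfaces}. Lecture Notes in Math. 1972, Springer, 2009.

\bibitem[Sch04]{Schroer} S.~Schr\"oer. Some Calabi--Yau threefolds with
  obstructed deformations over the Witt vectors. {\it Compos. Math.}
  140 (2004).

\bibitem[Ses77]{Seshadri} C.~S.~Seshadri. Geometric reductivity over
  arbitrary base. {\it Adv. Math.} 26 (1977).

\bibitem[Sie04]{Siebert} B.~Siebert. Virtual fundamental classes,
  global normal cones and Fulton's canonical classes. In {\it Frobenius
    manifolds}, Aspects Math. E36, Vieweg, 2004.

\bibitem[Sta]{Stacks} The Stacks project authors. {\it The Stacks
  project}.

\bibitem[Tha96]{Thaddeus} M.~Thaddeus. Geometric invariant theory and
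  flips. {\it J. Amer. Math. Soc.} 9 (1996).

\bibitem[Tho00]{Thomas} R.~P.~Thomas. A holomorphic Casson invariant
  for Calabi--Yau 3-folds, and bundles on K3 fibrations. {\it J.
    Differential Geom.} 54 (2000).

\bibitem[TV07]{TV} B.~To\"en and M.~Vaqui\'e. Moduli of objects in
  dg-categories. {\it Ann. Sci. \'Ecole Norm. Sup.} 40 (2007).

\end{thebibliography}
\end{small}

\end{document}
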